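\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ovr}{\mathrm{ovr}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\scalar}[1]{\langle #1\rangle}

\title{Global Convergence of Iterated Intersection Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Milman, Shabelman and Yehudayoff proved that for $n\ge3$, centered ellipsoids are the only star bodies in $\R^n$ satisfying $I^2K=cK$, where $I$ is the intersection body operator. We show that ellipsoids attract every orbit: for any star body $K$, the iterates $I^mK$ converge to the Euclidean ball in the Banach--Mazur distance, at the optimal rate $(3/(n+1))^m$. This removes the smallness assumption from a theorem of Fish, Nazarov, Ryabogin and Zvavitch. After normalization the convergence is smooth, so $I^mK$ is eventually convex. Convergence in measure, at the same rate, holds for every Borel set of finite positive volume, and may fail for infinite volume. The main step is to show that an orbit cannot split into several ellipsoids which drift apart. We also obtain global convergence, with the optimal rate, for the intersection bodies of every lower order.
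\end{abstract}

\section{Introduction}

To a Borel function $\rho:\S^{n-1}\to[0,\infty]$ one associates the star-shaped set $K=\{r\theta\in\R^n: 0\le r\le\rho(\theta)\}$, with radial function $\rho_K=\rho$. When $\rho$ is finite, positive and continuous, $K$ is a star body. Following Lutwak \cite{Lutwak}, the intersection body of a Borel set $K\subset\R^n$ is the star-shaped set $IK$ with
\[
\rho_{IK}(\theta)=|K\cap\theta^\perp|_{n-1}.
\]
Write $B_n$ for the Euclidean unit ball and $\omega_n$ for its volume. The operator $I$ maps a centered ellipsoid $E$ to a dilate of its polar $E^\circ$. It is therefore natural to follow the iterates $I^mK$ in the Banach--Mazur distance
\[
d_{BM}(K,B_n)=\inf\{d: E\subseteq K\subseteq dE\text{ for some centered ellipsoid }E\}.
\]
In the plane, $I$ merely rotates and dilates origin-symmetric star bodies, so \emph{we assume throughout that $n\ge3$}.

Fish, Nazarov, Ryabogin and Zvavitch \cite{FNRZ} proved that $d_{BM}(I^mK,B_n)\to1$ provided that $K$ is sufficiently close to the ball, and asked for all fixed and periodic points of $I$. The decisive global result is due to Milman, Shabelman and Yehudayoff \cite{MSY}: a star body satisfies $I^2K=cK$ iff it is a centered ellipsoid. More recently, Y.~Lin \cite[Theorem 1.2]{Lin} used a Lyapunov functional to show that periodic points of $I^2$ are fixed points (up to dilation), which together with \cite{MSY} classifies the periodic star bodies. Spektor \cite{Spektor} obtained the contraction ratio $\frac3{n+1}+o(1)$ in a Sobolev neighborhood of the ball. To our knowledge, the behavior of the orbit of a general star body has remained open.

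\medskip

Our main result describes every orbit. Set
\[
\lambda:=\frac{3}{n+1},\qquad \ovr(K):=\inf\big\{(|E|/|K|)^{1/n}: E\supseteq K\text{ is a centered ellipsoid}\big\}.
\]

\begin{thm}\label{thm:main}
Let $K$ be a star body in $\R^n$, $n\ge3$. Then
\[
d_{BM}(I^mK,B_n)\le1+C\lambda^m\qquad\forall m\ge m_0 .
\]
More precisely, there exist $A\in\SL_n$ and $c_m>0$ such that, with $A_m=A$ for even $m$ and $A_m=(A^{-1})^*$ for odd $m$, we have for every $k\ge0$
\[
\norm{c_m\,\rho_{A_mI^mK}-1}_{C^k(\S^{n-1})}\le C\lambda^m\qquad\forall m\ge m_0 .
\]
The constants $C,m_0$ depend only on $n$, $k$ and an upper bound for $\ovr(K)$.
\end{thm}

A convex body with the origin in its interior has $\ovr(K)\le4\sqrt n$, by the theorems of Rogers--Shephard and John applied to $K-K$. For such bodies the constants thus depend only on $n$ and $k$. Taking $k=2$, we obtain the following.

\begin{cor}
For every star body $K$ in $\R^n$, $n\ge3$, the body $I^mK$ is convex for all large $m$.
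\end{cor}

If convergence is understood in measure, no boundedness or regularity is needed.

\begin{thm}\label{thm:Borel}
Let $K\subset\R^n$, $n\ge3$, be a Borel set with $0<|K|<\infty$. There exist a centered ellipsoid $E$ of volume $\omega_n$ and constants $C,c_m>0$ such that
\[
\big|(c_mI^mK)\,\triangle\,E_m\big|\le C\lambda^m\qquad\forall m\ge1,
\]
where $E_m=E$ for even $m$ and $E_m=E^\circ$ for odd $m$.
\end{thm}

This contains the classifications of \cite{MSY,Lin} mentioned above, and extends them to unbounded sets. We stress that the theorem of \cite{MSY} is an ingredient of our proof.

\begin{cor}\label{cor:periodic}
Let $K\subset\R^n$, $n\ge3$, be a Borel set with $0<|K|<\infty$, and let $\ell\ge1$. Up to null-sets, $I^\ell K=cK$ for some $c>0$ iff $K$ is a centered ellipsoid (for even $\ell$) or a centered Euclidean ball (for odd $\ell$).
\end{cor}

The rate is best possible, the constants must depend on $K$, and finiteness of the volume cannot be dropped.

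\begin{prop}\label{prop:optimal}
Let $n\ge3$.
\begin{enumerate}
\item There exist an origin-symmetric convex body $K$ and $c>0$ with $d_{BM}(I^mK,B_n)\ge1+c\lambda^m$ for all $m$.
\item For each fixed $m$, the supremum of $d_{BM}(I^mK,B_n)$ over all star bodies $K$ is infinite.
\item The set $X=\{x:|x_1\cdots x_n|\le1\}$ satisfies $IX=cX$ up to a null-set for some $c\in(0,\infty)$, and $\rho_X\in L^s(\S^{n-1})$ for every $s<n$.
\end{enumerate}
\end{prop}

Let $\Rad$ be the spherical Radon transform, normalized by $\Rad1=1$. Gardner's Open Problems 8.6--8.7 in \cite{Gardner} concern the whole family of operators $I_i$, $1\le i\le n-1$, given by $\rho_{I_iK}=\omega_{n-1}\Rad(\rho_K^i)$; here $I_{n-1}=I$. For $i\le n-2$, C.~Lin and Xiong \cite[Theorem 1.1]{LX} proved that a star body satisfies $I_i^2K=cK$ iff it is a centered ball. Building on this, we treat the remaining orders as well.

\begin{thm}\label{thm:lower}
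Let $K$ be a star body in $\R^n$ and let $1\le i\le n-2$. There exist $c_m>0$ such that for every $k\ge0$,
\[
\norm{c_m\,\rho_{I_i^mK}-1}_{C^k(\S^{n-1})}=O\Big(\Big(\frac{i}{n-1}\Big)^m\Big)\quad\text{as }m\to\infty .
\]
The rate cannot be improved, even for $k=0$.
\end{thm}

We now outline the proof of Theorems \ref{thm:main} and \ref{thm:Borel}, and indicate where its ideas come from.

\subsection{Monotonicity and the loss of compactness}

Put $p=n-1$ and $Tu=\Rad(u^p)$, so that $I$ acts on radial functions as a multiple of $T$. Iterating $T$ is the non-linear power method of Boyd \cite{Boyd}, applied to Busemann's intersection inequality. In particular, the ratio $|IK|/|K|^{n-1}$ cannot decrease along an orbit; this is the monotonicity exploited in \cite{Lin}. We use it to dilate the initial function so that the numbers $V_m=\norm{u_m}_n^n$, $u_m=T^mu_0$, decrease to a limit $V_\infty\ge1$. It then follows that $u_{m+2}-u_m\to0$ in $L^n$.

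If the orbit were precompact modulo $\SL_n$, the theorem of \cite{MSY} would identify its limit points. For origin-symmetric convex bodies this is so, by Busemann's convexity theorem and John's theorem. For star bodies there is a real obstruction: a union of several ellipsoids of equal volume and very different shapes is almost fixed by $I^2$, up to dilation.

\subsection{Decomposition into ellipsoids}

We show that this is the only obstruction. A bounded sequence of non-negative approximate solutions of $T^2u=u$ is, along a subsequence, asymptotic to a sum of $N$ radial functions of ellipsoids of volume $\omega_n$. Consequently $V_\infty=N$ is an integer. This is an analogue of Struwe's global compactness theorem \cite{Struwe}. It relies on the fact that a set with a large intersection body must substantially overlap some ellipsoid. Inverse theorems of this kind for Radon-like transforms are due to Christ \cite{ChristQ}; we give a short Fourier-analytic proof of the version we need.

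\subsection{Excluding several ellipsoids}

The heart of the matter is the one-sided \L ojasiewicz inequality
\begin{equation}\label{eq:intro-Loj}
V_m-N\le C\norm{u_{m+2}-u_m}_n^2\qquad\text{for large }m.
\end{equation}
It shows that $(u_{2m})$ is a Cauchy sequence, so that $N=1$ after all. The idea of excluding bubbling by such an inequality comes from Brendle's work on the Yamabe flow \cite{Brendle}. Interactions between bubbles were analyzed in the conformal setting by Bahri--Coron \cite{BC} and Figalli--Glaudo \cite{FG}.

What makes (\ref{eq:intro-Loj}) accessible here is the constraint $\int u_m^p\,\rho_E\,d\sigma\le1$, valid for \emph{every} centered ellipsoid $E$ of volume $\omega_n$. We derive it by a variant of Kaplan's blow-up argument \cite{Kaplan}. Because of it, the interaction $\eps$ between the $N$ ellipsoids enters the estimate with a favorable sign, while the errors are of order $\eps^{2(n-1)/n}$. These are negligible precisely when $n\ge3$.

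\subsection{Organization}

Section \ref{sec:prelim} collects notation and background. Section \ref{sec:balanced} introduces the normalization of an orbit, and Section \ref{sec:inverse} contains the inverse theorem. Approximate solutions are studied in Section \ref{sec:approx}, where (\ref{eq:intro-Loj}) is established. Section \ref{sec:proof} completes the proofs of Theorems \ref{thm:main} and \ref{thm:Borel} and of Corollary \ref{cor:periodic}. Proposition \ref{prop:optimal} and Theorem \ref{thm:lower} are proved in Section \ref{sec:optimal}, and Section \ref{sec:conclude} lists what remains open. The regularity estimates are deferred to Appendix \ref{sec:app}, which uses only Lemma \ref{lem:compact} and the facts preceding it.

\section{Preliminaries and notation}\label{sec:prelim}

We keep the abbreviation $p=n-1\ge2$. Let $\sigma$ be the uniform probability measure on $\S^{n-1}$. We write $L^s=L^s(\sigma)$, with norm $\norm\cdot_s$, and $\scalar{f,h}=\int fh\,d\sigma$. The cone of non-negative functions in $L^n$ is $L^n_+$, and $x\cdot y$ is the Euclidean scalar product. Constants $C,c>0$ may change from line to line. We often use that a sequence which is bounded in $L^n$ and converges in $L^1$ also converges in $L^s$ for every $s<n$.

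The transform $\Rad f(\theta)$ is the average of $f$ over $\S^{n-1}\cap\theta^\perp$. The operator $\Rad$ is positive and symmetric, commutes with rotations, preserves integrals, and is a contraction on every $L^s$. On the space $\H_\ell$ of spherical harmonics of degree $\ell$ it acts as a scalar $\nu_\ell$, where $\nu_\ell=0$ for odd $\ell$, $\nu_0=1$, and $\nu_{\ell+2}=-\frac{\ell+1}{n+\ell-1}\nu_\ell$ (see \cite[Section 3.4]{Groemer}). Hence $\nu_\ell\to0$ and
\begin{equation}\label{eq:spectrum}
p\nu_0=p,\qquad p\nu_2=-1,\qquad p\nu_4=\lambda,\qquad |p\nu_\ell|\le\lambda\quad\forall\ell\notin\{0,2\}.
\end{equation}

Busemann's intersection inequality \cite{Busemann}, extended to star bodies by Petty \cite{Petty}, says that centered balls maximize $|IK|$ for a given volume. By polar coordinates and density, it is equivalent to
\begin{equation}\label{eq:Busemann}
\norm{\Rad f}_n\le\norm f_{n/p}\qquad\forall f\in L^{n/p}.
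\end{equation}
For $1\le i\le p$ let $T_iu=\Rad(u^i)$, and $T=T_p$. By (\ref{eq:Busemann}) and H\"older's inequality, $\norm{\Rad(u_1\cdots u_i)}_n\le\prod_j\norm{u_j}_n$. Thus $T_i$ is a continuous polynomial map on $L^n$, and is Lipschitz on bounded sets.

\begin{lem}\label{lem:compact}
The operator $\Rad$ is compact on $L^n$, and also from $L^{n/p}$ to $L^1$. For $w\in L^n$ and $1\le i\le p$, the operator $h\mapsto\Rad(w^{i-1}h)$ is compact on $L^n$.
\end{lem}
\begin{proof}
$\Rad$ is compact on $L^2$ and bounded on $L^1$ and $L^\infty$. By Krasnosel'skii's interpolation theorem \cite{Kras}, it is compact on $L^s$ for all $1<s<\infty$. This gives the first assertion, and the second one for bounded $w$. In general, approximate $w$ in $L^n$ by bounded functions; the corresponding operators converge in norm.
\end{proof}

For a Borel set $K$, define $u_K(\theta)=\big(p\int_0^\infty1_K(r\theta)r^{n-2}dr\big)^{1/p}$, which equals $\rho_K(\theta)$ if $K$ is star-shaped. Then
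\begin{equation}\label{eq:uK}
\rho_{IK}=\omega_{n-1}Tu_K,\qquad\omega_n\norm{u_K}_n^n\le|K|.
\end{equation}
The identity follows by polar coordinates in $\theta^\perp$. The inequality holds because, among subsets of $[0,\infty)$ with a given $r^{n-2}dr$-measure, the initial interval has the least $r^{n-1}dr$-measure. In particular, $u_K\in L^n_+\setminus\{0\}$ whenever $0<|K|<\infty$.

\medskip

Functions on the sphere are extended to $\R^n\setminus\{0\}$ as $(-1)$-homogeneous functions. The group $\SL_n$ then acts by $(gu)(x)=u(g^{-1}x)$, so that $\rho_{gK}=g\rho_K$. Write $\check g=(g^{-1})^*$. Since $|gK|=|K|$ and $I(gK)=\check g\,IK$ (see \cite[Theorem 8.1.6]{Gardner}), polarization and density give, for $u_j\in L^n$ and $1\le l\le n$,
\begin{equation}\label{eq:covariance}
\norm{(gu_1)\cdots(gu_l)}_{n/l}=\norm{u_1\cdots u_l}_{n/l},\qquad
\Rad\big((gu_1)\cdots(gu_p)\big)=\check g\,\Rad(u_1\cdots u_p).
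\end{equation}
Let $\E=\{g1:g\in\SL_n\}$ be the set of radial functions of centered ellipsoids of volume $\omega_n$. For $e=g1$ we have $\norm e_n=1$, and $\check e:=Te=\check g1$ is the radial function of the polar ellipsoid. By (\ref{eq:covariance}),
\begin{equation}\label{eq:frame}
\scalar{|u|,e^p}=\norm{g^{-1}u}_1 .
\end{equation}
In particular, compact subsets of $\SL_n$ act on $L^1$ with uniformly bounded norms. We write $g_k\to\infty$ if $g_k$ leaves every compact subset of $\SL_n$.

\begin{lem}\label{lem:escape}
If $g_k\to\infty$ and $\phi\in L^n$, then $g_k\phi\to0$ in $L^1$, and hence weakly in $L^n$.
\end{lem}
\begin{proof}
Every subsequence has a further one along which $g_k^{-1}/\norm{g_k^{-1}}$ converges to a non-zero matrix. Off the kernel of that matrix, $(g_k1)(\theta)=|g_k^{-1}\theta|^{-1}\to0$. As $\norm{g_k1}_n=1$, we get $\norm{g_k1}_1\to0$. The claim follows for bounded $\phi$ from $|g_k\phi|\le\norm\phi_\infty g_k1$, and in general by density, since each $g_k$ is an isometry of $L^n$.
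\end{proof}

The theorem of Milman--Shabelman--Yehudayoff will be used in the following form.

\begin{prop}\label{prop:MSY}
If $w\in L^n_+$ and $T^2w=w$, then $w=0$ or $w\in\E$.
\end{prop}
\begin{proof}
Assume $w\ne0$. By Proposition \ref{prop:regularity}, $w$ is the radial function of a star body $K$, and $I^2K$ is a dilate of $K$. By \cite[Theorem 1.1]{MSY}, $w=te$ with $e\in\E$ and $t>0$. The equation gives $t^{p^2}=t$, so $t=1$.
\end{proof}

\section{Balanced orbits}\label{sec:balanced}

In this section $2\le i\le p$ and $q=i+1$; the case of main interest is $i=p$, $q=n$. Interpolating between (\ref{eq:Busemann}) and the $L^2$ bound gives $\norm{\Rad f}_q\le\norm f_{q/i}$. For $u_0\in L^n_+\setminus\{0\}$, put
\[
u_m=T_i^mu_0,\qquad V_m=\norm{u_m}_q^q,\qquad\Phi_m=V_{m+1}/V_m^i\in(0,1].
\]
The numbers $\Phi_m$ do not change when $u_0$ is multiplied by a positive constant.

\begin{lem}\label{lem:balanced}
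The sequence $(\Phi_m)$ is non-decreasing. There is a number $t(u_0)>0$, depending continuously on $u_0\in L^n_+\setminus\{0\}$, such that the orbit of $t(u_0)u_0$ satisfies
\begin{equation}\label{eq:balanced}
1\le V_{m+1}\le V_m\le\Phi_m^{-1/(i-1)}\qquad\forall m\ge0 .
\end{equation}
\end{lem}
\begin{proof}
By the symmetry of $\Rad$,
\begin{equation}\label{eq:cross}
V_{m+1}=\scalar{u_{m+1}^i,\Rad(u_m^i)}=\scalar{u_{m+2},u_m^i}.
\end{equation}
H\"older's inequality gives $V_{m+1}^q\le V_{m+2}V_m^i$, which is the same as $\Phi_m\le\Phi_{m+1}$. Choose the multiple of $u_0$ for which the identity
\[
\log V_m=-\sum_{j\ge0}i^{-j-1}\log\Phi_{m+j}
\]
holds at $m=0$. Since $\log V_{m+1}=i\log V_m+\log\Phi_m$, it then holds for all $m$, and (\ref{eq:balanced}) follows. As $\Phi_0\le\Phi_j\le1$, the series converges locally uniformly in $u_0$, which gives the continuity.
\end{proof}

An orbit satisfying (\ref{eq:balanced}) is called \emph{balanced}.

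\begin{lem}\label{lem:dissipation}
A balanced orbit satisfies
\[
\norm{u_{m+3}-u_{m+1}}_q^2\le C(V_m-V_{m+1}),
\]
where $C$ depends only on $n$ and an upper bound for $V_0$.
\end{lem}
\begin{proof}
Taylor's formula for $b\mapsto b^q$ gives $\frac iqa^q+\frac1qb^q-a^ib\ge c(a+b)^{i-1}(a-b)^2$ for $a,b\ge0$. Take $a=u_m$, $b=u_{m+2}$ and integrate. By (\ref{eq:cross}) and $V_{m+2}\le V_{m+1}$,
\[
c\int(a+b)^{i-1}(a-b)^2d\sigma\le\tfrac iqV_m+\tfrac1qV_{m+2}-V_{m+1}\le V_m-V_{m+1}.
\]
Since $|a^i-b^i|\le i(a+b)^{i-1}|a-b|$ and $\frac iq=\frac12+\frac{i-1}{2q}$, H\"older's inequality yields
\[
\norm{u_{m+1}-u_{m+3}}_q^2\le\norm{a^i-b^i}_{q/i}^2\le i^2\norm{a+b}_q^{i-1}\int(a+b)^{i-1}(a-b)^2d\sigma.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:Kaplan}
If $i=p$, a balanced orbit satisfies $\scalar{u_m^p,e}\le1$ for all $m\ge0$ and $e\in\E$.
\end{lem}
\begin{proof}
Write $e=g1$ and let $w_j=T^j(g^{-1}u_m)$. By (\ref{eq:covariance}), $\norm{w_j}_n=\norm{u_{m+j}}_n$ is bounded. On the other hand, $\norm{w_{j+1}}_1=\norm{w_j}_p^p\ge\norm{w_j}_1^p$ by Jensen's inequality. So $\norm{w_1}_1>1$ would force $\norm{w_j}_1\to\infty$. Hence $\scalar{u_m^p,e}=\norm{w_0}_p^p=\norm{w_1}_1\le1$.
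\end{proof}

\section{An inverse theorem for Busemann's inequality}\label{sec:inverse}

For $u\in L^n$ define
\[
a(u):=\sup_{e\in\E}\scalar{|u|,e^p}=\sup_{g\in\SL_n}\norm{g^{-1}u}_1 .
\]
This is a norm, and $a(u)\le\norm u_n$.

\begin{prop}\label{prop:inverse}
If $(u_k)$ is bounded in $L^n_+$ and $a(u_k)\to0$, then $\norm{Tu_k}_n\to0$.
\end{prop}

We use one known rearrangement inequality (see \cite{Christ84,PP} and \cite[Section 4.1]{MSY}). If $Z\subset\R^n$ is compact and $B_Z$ is the centered ball of the same volume, then
\begin{equation}\label{eq:rearrangement}
\int_{Z^n}|\det(y_1,\dots,y_n)|^{-1/2}dy\le\int_{B_Z^n}|\det(y_1,\dots,y_n)|^{-1/2}dy=C_n|Z|^{n-1/2}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:inverse}]
By homogeneity and density it suffices to consider $u=\rho_K$ for a star body $K$ with $\norm u_n\le1$. Put $Z=IK$. Then $|K|,|Z|\le C$, and $|Z|$ is a constant multiple of $\norm{Tu}_n^n$. All constants in this proof depend only on $n$.

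\smallskip\noindent\emph{Step 1: from hyperplanes to slabs.} Let $\phi\in C_c^\infty(\R^n)$ with $0\le\phi\le1_K$, and let $\hat\phi(\xi)=\int\phi(x)\exp(-2\pi\sqrt{-1}\,x\cdot\xi)dx$. For $y\neq0$ and $S>0$, Fourier inversion applied to the marginal of $\phi$ in the direction of $y$ gives
\[
\frac1{|y|}\int_{y^\perp}\phi=\int_\R\hat\phi(sy)\,ds=\int\phi(x)\frac{\sin(2\pi S\,x\cdot y)}{\pi\,x\cdot y}\,dx+\int_{|s|>S}\hat\phi(sy)\,ds .
\]
We integrate this over $y\in Z$. By Cauchy--Schwarz and Plancherel, $\int_Z|\hat\phi(sy)|dy\le|Z|^{1/2}|K|^{1/2}|s|^{-n/2}$, which is integrable over $|s|>S$ because $n\ge3$. Given $b>0$, the kernel in the first term is at most $2S$ on
\[
G=\{(x,y)\in K\times Z:|x\cdot y|\le b\},
\]
and at most $1/b$ in absolute value elsewhere on $K\times Z$. Let $\phi$ increase to the indicator of the interior of $K$. The left-hand side then increases to $\rho_Z(y)$, which is at least $1$ on $Z$. Therefore
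\begin{equation}\label{eq:slab}
|Z|\le2S|G|+Cb^{-1}+CS^{1-n/2}.
\end{equation}

\smallskip\noindent\emph{Step 2: from slabs to ellipsoids.} By H\"older's inequality and Fubini's theorem,
\[
|G|^n\le|K|^{n-1}\int_{Z^n}\big|\{x\in K:|x\cdot y_j|\le b,\ j=1,\dots,n\}\big|\,dy_1\cdots dy_n .
\]
Let $\gamma>0$. By (\ref{eq:rearrangement}), the tuples with $|\det(y_1,\dots,y_n)|<\gamma$ contribute at most $C\gamma^{1/2}$. For any other tuple, the $n$ slabs intersect inside the ellipsoid $\{x:\sum_j(x\cdot y_j)^2\le nb^2\}$. Its radial function is $te$, with $e\in\E$ and $t\le\sqrt n\,b\gamma^{-1/n}$. The volume of its intersection with $K$ is
\[
\omega_n\int\min(u,te)^nd\sigma\le\omega_nt^p\scalar{u,e^p}\le\omega_nt^pa(u).
\]
Hence $|G|^n\le C\gamma^{1/2}+Cb^p\gamma^{-p/n}a(u)$. Inserting this in (\ref{eq:slab}), we can make $|Z|$ as small as we wish by taking first $S$ and $b$ large, then $\gamma$ small, and finally $a(u)$ small.
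\end{proof}

\section{Approximate solutions}\label{sec:approx}

Throughout this section $\delta(u):=\norm{T^2u-u}_n$. By (\ref{eq:covariance}), $\delta(gu)=\delta(u)$ for $g\in\SL_n$.

\subsection{Sums of ellipsoids}

Given $e_1,\dots,e_N\in\E$, write
\[
U=\sum_je_j,\qquad\check U=\sum_j\check e_j,\qquad\eps=\sum_{j\ne l}\scalar{e_j^p,e_l}.
\]
Since $\scalar{e_j^p,e_l}=\scalar{e_j^p,\Rad(\check e_l^p)}=\scalar{\check e_j,\check e_l^p}$, the families $(e_j)$ and $(\check e_j)$ have the same \emph{interaction} $\eps$.

\begin{lem}\label{lem:interaction}
With constants depending only on $n$ and $N$,
\begin{equation}\label{eq:interaction}
\eps\le\norm U_n^n-N\le C\eps,
\end{equation}
and for every $r\in L^n$ with $\norm r_n\le1$,
\begin{equation}\label{eq:linearize}
\Big\Vert T(U+r)-\check U-p\sum_j\Rad(e_j^{p-1}r)\Big\Vert_n\le C\big(\eps^{p/n}+\eps^{(p-1)/n}\norm r_n+\norm r_n^2\big).
\end{equation}
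\end{lem}
\begin{proof}
The expansion of $U^n-\sum_je_j^n$ contains every term $e_j^pe_l$ with $j\ne l$. Each of its monomials is pointwise at most $\max_{j\ne l}e_j^pe_l$. This proves (\ref{eq:interaction}).

For $1\le d\le n$, the superadditivity of $x\mapsto x^{n/d}$ gives $(U^d-\sum_je_j^d)^{n/d}\le U^n-\sum_je_j^n$. Hence $\norm{U^d-\sum_je_j^d}_{n/d}\le(C\eps)^{d/n}$. Now write
\[
(U+r)^p=U^p+pU^{p-1}r+O(U^{p-2}r^2+|r|^p).
\]
The remainder has $L^{n/p}$ norm at most $C\norm r_n^2$. Use the previous estimate with $d=p$ and $d=p-1$, and apply (\ref{eq:Busemann}).
\end{proof}

We call sequences $(g_{1,k})_k,\dots,(g_{N,k})_k$ in $\SL_n$ \emph{separated} if $g_{j,k}^{-1}g_{l,k}\to\infty$ whenever $j\ne l$. The sequences $(\check g_{j,k})$ are then separated too. We put $e_{j,k}=g_{j,k}1$ and define $U_k,\check U_k,\eps_k$ accordingly. By (\ref{eq:frame}) and Lemma \ref{lem:escape} we have $\eps_k\to0$, and so Lemma \ref{lem:interaction} gives
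\begin{equation}\label{eq:separated}
\norm{U_k}_n^n\to N,\qquad\norm{TU_k-\check U_k}_n\to0,\qquad\norm{T\check U_k-U_k}_n\to0 .
\end{equation}

\subsection{Decomposition}

\begin{prop}\label{prop:decomposition}
Let $(u_k)$ be bounded in $L^n_+$, with $\delta(u_k)\to0$. After passing to a subsequence, there exist $N\ge0$ and separated sequences $(g_{j,k})$, $1\le j\le N$, such that $\norm{u_k-U_k}_n\to0$. In particular, $\norm{u_k}_n^n\to N$.
\end{prop}
\begin{proof}
\emph{Step 1: possible limits.} Let $g_k\in\SL_n$ be arbitrary and put $w_k=g_k^{-1}u_k$. Then $w_k=\Rad((Tw_k)^p)+o(1)$ in $L^n$, and $(Tw_k)^p$ is bounded in $L^{n/p}$. By Lemma \ref{lem:compact}, a subsequence of $(w_k)$ converges in $L^1$ to some $w\in L^n_+$. Since $p<n$, the map $T$ is continuous in the $L^1$ metric on bounded subsets of $L^n$. Hence $T^2w=w$, and $w\in\{0\}\cup\E$ by Proposition \ref{prop:MSY}.

\smallskip\noindent\emph{Step 2: extraction.} Suppose that along some subsequence there are $N$ separated sequences with $g_{j,k}^{-1}u_k\to1$ in $L^1$ for each $j$. By (\ref{eq:frame}) and (\ref{eq:separated}),
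\[
N=\lim_k\sum_j\scalar{u_k,e_{j,k}^p}\le\limsup_k\scalar{u_k,U_k^p}\le N^{p/n}\sup_k\norm{u_k}_n .
\]
So there is a largest such $N$, possibly $0$. Fix a corresponding subsequence and put $r_k=u_k-U_k$. By Lemma \ref{lem:escape}, $g_{j,k}^{-1}r_k\to0$ in $L^1$ for each $j$.

We claim that $a(r_k)\to0$. Otherwise, $\norm{g_k^{-1}r_k}_1\ge c>0$ along a further subsequence, for suitable $g_k$. We may assume that each sequence $g_k^{-1}g_{j,k}$ either converges or tends to infinity. If one of them converges, then $g_k^{-1}r_k=(g_k^{-1}g_{j,k})g_{j,k}^{-1}r_k\to0$ in $L^1$, which is impossible. So all of them tend to infinity, and $g_k^{-1}U_k\to0$ in $L^1$. By Step 1, a subsequence of $g_k^{-1}u_k$ then converges in $L^1$ to $g1$ for some $g\in\SL_n$. Adjoining the sequence $(g_kg)$ contradicts the maximality of $N$.

\smallskip\noindent\emph{Step 3: strong convergence.} Pointwise,
\[
|u_k^p-U_k^p|\le C|r_k|^p+C\sum_je_{j,k}^{p-1}|r_k|.
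\]
By Proposition \ref{prop:inverse}, $\Rad(|r_k|^p)\to0$ in $L^n$. By (\ref{eq:covariance}), $\norm{e_{j,k}^{p-1}r_k}_{n/p}=\norm{g_{j,k}^{-1}r_k}_{n/p}$, which tends to $0$ because $n/p<n$. Thus $Tu_k=TU_k+o(1)=\check U_k+o(1)$ in $L^n$. Applying $T$ once more gives $u_k=T^2u_k+o(1)=U_k+o(1)$.
\end{proof}

\subsection{Size of the remainder}

\begin{prop}\label{prop:remainder}
In Proposition \ref{prop:decomposition}, the separated sequences can be chosen so that, for some $C$ and all large $k$,
\[
\norm{u_k-U_k}_n\le C\big(\delta(u_k)+\eps_k^{p/n}\big).
\]
\end{prop}
\begin{proof}
\emph{Step 1: choice of the ellipsoids.} Fix $j$. On the compact set of traceless symmetric matrices $A$ with $\norm A\le1$, the functions
\[
A\mapsto\scalar{g_{j,k}^{-1}u_k,(\exp(A)1)^p}
\]
converge uniformly to $\scalar{1,(\exp(A)1)^p}$. By the equality case of H\"older's inequality, the limit has its unique maximum at $A=0$. So these functions have maximizers $A_k\to0$. Replace $g_{j,k}$ by $g_{j,k}\exp(A_k)$. This preserves the separation, and changes $e_{j,k}$ by $o(1)$ in $L^n$.

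For large $k$, the new $e_{j,k}$ is a local maximizer of $e\mapsto\scalar{u_k,e^p}$ on $\E\cong\SL_n/\mathrm{SO}_n$. The derivative of $(\exp(tA)1)^p(\theta)=|\exp(-tA)\theta|^{-p}$ at $t=0$ is $p\,A\theta\cdot\theta$, and these functions make up $\H_2$. Hence $g_{j,k}^{-1}u_k$ is orthogonal to $\H_2$. Put $r_k=u_k-U_k$. Since $1\perp\H_2$ and $\norm{g_{j,k}^{-1}e_{l,k}}_1=\scalar{e_{j,k}^p,e_{l,k}}$, we get
\begin{equation}\label{eq:orthogonal}
|\scalar{g_{j,k}^{-1}r_k,Y}|\le\eps_k\norm Y_\infty\qquad\forall Y\in\H_2 .
\end{equation}

\smallskip\noindent\emph{Step 2: linearization.} Put $\tilde r_k=Tu_k-\check U_k$ and $\beta_k=\norm{r_k}_n+\norm{\tilde r_k}_n$, so that $\beta_k\to0$. If the assertion fails, then along a subsequence $\beta_k>0$ and $\delta(u_k)+\eps_k^{p/n}=o(\beta_k)$. Apply (\ref{eq:linearize}) to $u_k=U_k+r_k$ and to $Tu_k=\check U_k+\tilde r_k$. In view of (\ref{eq:covariance}), we obtain in $L^n$
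\[
\tilde r_k=p\sum_j\check g_{j,k}\Rad(g_{j,k}^{-1}r_k)+o(\beta_k),\qquad
r_k=p\sum_jg_{j,k}\Rad(\check g_{j,k}^{-1}\tilde r_k)+o(\beta_k).
\]
Pass to a subsequence along which $g_{j,k}^{-1}r_k/\beta_k$ and $\check g_{j,k}^{-1}\tilde r_k/\beta_k$ converge weakly in $L^n$, to $\phi_j$ and $\psi_j$ respectively. As $\Rad$ is compact on $L^n$, we have, with errors measured in the $L^n$ norm,
\begin{equation}\label{eq:strong}
\tilde r_k/\beta_k=p\sum_j\check g_{j,k}\Rad\phi_j+o(1),\qquad r_k/\beta_k=p\sum_jg_{j,k}\Rad\psi_j+o(1).
\end{equation}
Apply $\check g_{j,k}^{-1}$ to the first identity and $g_{j,k}^{-1}$ to the second, and take weak limits using Lemma \ref{lem:escape}. This gives $\psi_j=p\Rad\phi_j$ and $\phi_j=p\Rad\psi_j$. By (\ref{eq:spectrum}), it follows that $\phi_j\in\H_2$. But $\eps_k=o(\beta_k)$, so (\ref{eq:orthogonal}) shows that $\phi_j\perp\H_2$. Hence $\phi_j=\psi_j=0$ for all $j$, and (\ref{eq:strong}) contradicts the definition of $\beta_k$.
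\end{proof}

\subsection{The \L ojasiewicz inequality}

\begin{thm}\label{thm:Loj}
For every integer $N\ge1$ there exist $\eta,C>0$ with the following property. If $u\in L^n_+$ satisfies
\[
\sup_{e\in\E}\scalar{u^p,e}\le1,\qquad\big|\norm u_n^n-N\big|\le\eta,\qquad\delta(u)\le\eta,
\]
then $\norm u_n^n-N\le C\delta(u)^2$.
\end{thm}
\begin{proof}
Otherwise there are $u_k$ satisfying the hypotheses with $\eta=1/k$, such that $\norm{u_k}_n^n-N>k\delta(u_k)^2$. Along a subsequence, write $u_k=U_k+r_k$ as in Proposition \ref{prop:remainder}. The number of summands in $U_k$ is $\lim\norm{u_k}_n^n=N$. By Taylor's formula and H\"older's inequality,
\begin{align*}
\norm{u_k}_n^n&=\norm{U_k}_n^n+n\scalar{U_k^p,r_k}+O(\norm{r_k}_n^2),\\
\scalar{u_k^p,U_k}&=\norm{U_k}_n^n+p\scalar{U_k^p,r_k}+O(\norm{r_k}_n^2).
\end{align*}
Eliminating the linear term,
\[
p\norm{u_k}_n^n=n\scalar{u_k^p,U_k}-\norm{U_k}_n^n+O(\norm{r_k}_n^2).
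\]
By hypothesis $\scalar{u_k^p,U_k}\le N$, and by (\ref{eq:interaction}) $\norm{U_k}_n^n\ge N+\eps_k$. Therefore
\[
p\big(\norm{u_k}_n^n-N\big)\le-\eps_k+C\norm{r_k}_n^2\le-\eps_k+C\eps_k^{2p/n}+C\delta(u_k)^2 .
\]
Since $2p/n>1$ and $\eps_k\to0$, the right-hand side is at most $C\delta(u_k)^2$ for large $k$. This is a contradiction.
\end{proof}

\section{Completing the proofs}\label{sec:proof}

Both main theorems follow from the next statement, in which $t(u)$ is given by Lemma \ref{lem:balanced} with $i=p$.

\begin{thm}\label{thm:analytic}
Let $\mathcal C$ be a compact subset of $L^n_+\setminus\{0\}$. There is $C=C(n,\mathcal C)$ such that for every $u\in\mathcal C$ there exists $g\in\SL_n$ with $\norm{g^{-1}}\le C$ and
\[
\norm{T^m(t(u)\,g^{-1}u)-1}_n\le C\lambda^m\qquad\forall m\ge0 .
\]
\end{thm}
\begin{proof}
\emph{Step 1: convergence.} Fix $u$, and let $(u_m)$ be the balanced orbit of $u_0=t(u)u$. Then $V_m$ decreases to some $V_\infty\ge1$, and $\delta(u_m)\to0$ by Lemma \ref{lem:dissipation}. By Proposition \ref{prop:decomposition}, $V_\infty=N$ is an integer. By Lemma \ref{lem:Kaplan}, Theorem \ref{thm:Loj} applies to $u_{m+1}$ for all large $m$. Together with Lemma \ref{lem:dissipation}, it gives
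\begin{equation}\label{eq:recursion}
0\le V_{m+1}-N\le C\delta(u_{m+1})^2\le C'(V_m-V_{m+1}).
\end{equation}
Hence $V_{m+1}-N\le\frac{C'}{1+C'}(V_m-N)$. So $V_m-N$ decays geometrically, and by (\ref{eq:recursion}) so does $\delta(u_m)=\norm{u_{m+2}-u_m}_n$. Thus $u_{2m}$ converges in $L^n$ to a solution $e$ of $T^2e=e$ with $\norm e_n^n=N\ge1$. By Proposition \ref{prop:MSY}, $e\in\E$ and $N=1$. Consequently $u_{2m+1}\to\check e$ and $\Phi_m\to1$.

\smallskip\noindent\emph{Step 2: uniformity.} The $\Phi_m$ are continuous functions of $u\in\mathcal C$ which increase to $1$. By Dini's theorem they converge uniformly. By (\ref{eq:balanced}) and Lemma \ref{lem:dissipation}, $V_0$ is bounded on $\mathcal C$, and $V_m\to1$ and $\delta(u_m)\to0$ uniformly on $\mathcal C$. Therefore (\ref{eq:recursion}) holds with $N=1$, with constants and a starting index that depend only on $n$ and $\mathcal C$.

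In particular, $u_{2m}\to e$ uniformly on $\mathcal C$, so $e$ depends continuously on $u$ and ranges over a compact subset of $L^n$. Write $e=g1$. By Lemma \ref{lem:escape}, $g$ stays in a compact subset of $\SL_n$. Put $h_m=T^m(g^{-1}u_0)-1$. By (\ref{eq:covariance}), $\norm{h_m}_n$ equals $\norm{u_m-e}_n$ for even $m$ and $\norm{u_m-\check e}_n$ for odd $m$. Hence, for some $C$ and $\mu<1$ depending only on $n$ and $\mathcal C$,
\begin{equation}\label{eq:mu}
\norm{h_m}_n\le C\mu^m\qquad\forall m\ge0.
\end{equation}

\smallskip\noindent\emph{Step 3: the rate.} With $\Lambda=p\Rad$ we have $h_{m+1}=\Lambda h_m+Q_m$, where $\norm{Q_m}_n\le C\norm{h_m}_n^2\le C\mu^{2m}$. Let $P$ be the orthogonal projection onto $\H_0\oplus\H_2$. By (\ref{eq:spectrum}), $\Lambda$ does not decrease the $L^2$ norm on this finite-dimensional space. So $\norm{Ph_m}_2\le\norm{Ph_{m+1}}_2+\norm{Q_m}_2$, and since $h_m\to0$,
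\[
\norm{Ph_m}_n\le C\sum_{j\ge m}\norm{Q_j}_2\le C\mu^{2m}.
\]
Next, since $n/p\le2\le n$, (\ref{eq:Busemann}) and (\ref{eq:spectrum}) give for $j\ge1$
\[
\norm{\Lambda^j(\Id-P)f}_n\le p\norm{\Lambda^{j-1}(\Id-P)f}_2\le C\lambda^j\norm f_n ,
\]
and the resulting bound also holds for $j=0$. From $h_m=\Lambda^mh_0+\sum_{j<m}\Lambda^{m-1-j}Q_j$ we deduce
\[
\norm{(\Id-P)h_m}_n\le C\lambda^m+C\sum_{j<m}\lambda^{m-1-j}\mu^{2j}.
\]
Thus, provided that $\mu^2\ne\lambda$, (\ref{eq:mu}) holds with $\mu$ replaced by $\max(\lambda,\mu^2)$. Increase the initial $\mu$ slightly so that none of its powers equals $\lambda$. Finitely many repetitions then give (\ref{eq:mu}) with $\mu=\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Borel}]
Apply Theorem \ref{thm:analytic} to $\mathcal C=\{u_K\}$, and let $E=gB_n$. By (\ref{eq:uK}), for $m\ge1$ the function $u_m=T^m(t(u_K)u_K)$ is the radial function of a dilate $c_mI^mK$. By (\ref{eq:covariance}), $\norm{u_m-\rho_{E_m}}_n\le C\lambda^m$. Hence
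\[
|(c_mI^mK)\triangle E_m|=\omega_n\norm{u_m^n-\rho_{E_m}^n}_1\le C\norm{u_m-\rho_{E_m}}_n\le C\lambda^m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:periodic}]
By (\ref{eq:uK}), $I$ respects equality up to null-sets. If $I^\ell K=cK$, then every $I^{2\ell m}K$ is a dilate of $K$. By Theorem \ref{thm:Borel}, dilates of $K$ converge in measure to $E$, so $K$ is a dilate of $E$ up to a null-set. Finally, $I^\ell E$ is a dilate of $E$ for even $\ell$ and of $E^\circ$ for odd $\ell$, and $E^\circ$ is a dilate of $E$ iff $E$ is a ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\ovr(K)<D$. After a linear change of coordinates, we may assume that $\rho_K\le1$ and $\norm{\rho_K}_n\ge1/D$. For any $0\le\rho\le1$ with $\norm\rho_n\ge1/D$ we have $\norm{T\rho}_1=\norm\rho_p^p\ge D^{-n}$. Since $\Rad$ is compact on $L^n$, all of these functions $T\rho$ lie in one compact subset of $L^n_+\setminus\{0\}$. Let $\mathcal C$ be its image under $T$; it depends only on $n$ and $D$.

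Apply Theorem \ref{thm:analytic} to $u=T^2\rho_K\in\mathcal C$, and put $v_m=T^m(t(u)g^{-1}u)$ and $A=g^{-1}$. Then $v_m$ is a positive multiple of the radial function of $A_{m+2}I^{m+2}K$, and
\[
\norm{v_0}_\infty\le t(u)\norm{g^{-1}}\le C,\qquad\norm{v_m-1}_n\le C\lambda^m,
\]
with $C=C(n,D)$. By Proposition \ref{prop:regularity}, $\sup_m\norm{v_m}_\infty\le C(n,D)$. Lemma \ref{lem:smoothing} now provides $J=J(n,k)$ with
\[
\norm{v_{m+J}-1}_{C^k}\le C\norm{v_m-1}_2\le C(n,k,D)\lambda^m\qquad\forall m\ge0.
\]
This is the second assertion. The first follows by taking $k=0$.
\end{proof}

\section{Optimality and lower orders}\label{sec:optimal}

\subsection{Orbits near the ball}

Fix $s>(n-1)/2$, so that the Sobolev space $H^s=H^s(\S^{n-1})$ is a Banach algebra embedded in $C(\S^{n-1})$. Let $\Gamma$ be the group of signed permutations of the coordinates. For $i<p$, set $\mu_i=i/p$ and $Y_i=\theta_1\theta_2\in\H_2$. Set also $\mu_p=\lambda$ and $Y_p=\sum_j\theta_j^4-\frac3{n+2}\in\H_4$. Then $i\Rad Y_i=\pm\mu_iY_i$ in all cases.

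\begin{lem}\label{lem:local}
Let $1\le i\le p$, and let $h_0\in H^s$ have mean zero. If $i=p$, assume also that $h_0$ is $\Gamma$-invariant. Define $h_m$ by letting $1+h_m$ be the multiple of $T_i^m(1+h_0)$ with mean one. If $\norm{h_0}_{H^s}$ is small enough, then $\norm{h_m}_{H^s}\le2\mu_i^m\norm{h_0}_{H^s}$ for all $m$. If $h_0=tY_i$ with $t>0$ small enough, then $\norm{h_m}_\infty\ge c\mu_i^m$ for all $m$.
\end{lem}
\begin{proof}
Expanding the $i$-th power, $\norm{h_{m+1}-i\Rad h_m}_{H^s}\le C\norm{h_m}_{H^s}^2$ as long as $h_m$ is small. We also have $\norm{i\Rad h_m}_{H^s}\le\mu_i\norm{h_m}_{H^s}$ by (\ref{eq:spectrum}). For $i=p$ this uses that $h_m$ is $\Gamma$-invariant, and so has no component in $\H_2$. By induction,
\[
\norm{h_m}_{H^s}\le\mu_i^m\norm{h_0}_{H^s}\prod_{j<m}\big(1+2C\mu_i^{j-1}\norm{h_0}_{H^s}\big)\le2\mu_i^m\norm{h_0}_{H^s}.
\]
For $h_0=tY_i$, the numbers $b_m=\mu_i^{-m}|\scalar{h_m,Y_i}|$ therefore satisfy $|b_{m+1}-b_m|\le Ct^2\mu_i^m$. Hence $b_m\ge t\norm{Y_i}_2^2-Ct^2$, which is positive for small $t$.
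\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:optimal}]
(1) Let $\rho_K=1+tY_p$ with $t>0$ small, so that $K$ is convex. The body $Z=I^mK$ is $\Gamma$-invariant. An inclusion $E\subseteq Z\subseteq dE$ means that $\rho_Z^{-2}\le F\le d^2\rho_Z^{-2}$ for a quadratic form $F$. Averaging over $\Gamma$ turns $F$ into a multiple of $|x|^2$. So $d_{BM}(Z,B_n)=\max\rho_Z/\min\rho_Z\ge1+\norm{h_m}_\infty$, and Lemma \ref{lem:local} applies.

(2) Let $g_k\to\infty$, and let $Z_k$ be the star body with radial function $T^m(\max(1,g_k1))$. It is a dilate of $I^m(B_n\cup g_kB_n)$. By (\ref{eq:Busemann}), $|Z_k|$ is bounded in $k$. By the monotonicity of $T$, $Z_k$ contains $B_n$, as well as $g_kB_n$ or $\check g_kB_n$, so its diameter tends to infinity. If $E_k\subseteq Z_k\subseteq d_kE_k$ with $(d_k)$ bounded, then the ellipsoids $d_kE_k$ contain $B_n$ and have bounded volume, hence bounded diameter. This is a contradiction.

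(3) We have $\rho_X(x)=|x_1\cdots x_n|^{-1/n}$. For $s<n$ the function $\rho_X^s\exp(-|x|^2)$ is integrable on $\R^n$, so $\rho_X\in L^s$. Taking $s=p$ shows that $\rho_{IX}$ is finite almost everywhere. The set $X$, and hence $IX$, is invariant under all diagonal matrices of determinant $\pm1$. These act transitively on $\{|x_1\cdots x_n|=1\}$. So $\rho_{IX}=c\rho_X$ off the coordinate hyperplanes, with $0<c<\infty$.
\end{proof}

\subsection{Lower orders}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We first find a multiple of $\rho_K$ whose $T_i$-orbit $(u_m)$ converges to $1$ in $L^n$. For $i=1$, take the multiple with mean one. The orbit is uniformly bounded, and converges to $1$ in $L^2$ by (\ref{eq:spectrum}).

For $2\le i\le n-2$, take the balanced orbit, which is bounded in $L^q$, $q=i+1$. By interpolation, $\Rad:L^a\to L^b$ is bounded whenever $(1/a,1/b)$ lies in the triangle with vertices $(0,0)$, $(1,1)$ and $(p/n,1/n)$. Since $2<q<n$, the point $(i/q,1/q)$ is interior to this triangle, and so is $(i/r,1/r)$ for every $r\in[q,2n]$. Hence there is $\gamma>0$ such that $T_i$ maps bounded subsets of $L^r$ to bounded subsets of $L^{r+\gamma}$ for all $r\in[q,2n]$. After finitely many steps we conclude that $(u_m)$ is bounded in $L^{2n}$.

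By Lemma \ref{lem:compact} the orbit is precompact in $L^1$, and hence in $L^n$. By Lemma \ref{lem:dissipation} and (\ref{eq:balanced}), each limit point $w$ satisfies $T_i^2w=w$ and $\norm w_q\ge1$. By Proposition \ref{prop:regularity}, $w$ is the radial function of a star body. The theorem of Lin--Xiong \cite{LX} shows that $w$ is constant, and so $w=1$. Thus $u_m\to1$ in $L^n$.

In both cases, Proposition \ref{prop:regularity} and Lemma \ref{lem:smoothing} give $u_m\to1$ in every $C^k$. Apply Lemma \ref{lem:local}, with $s$ arbitrarily large, to a late term of the orbit divided by its mean. This gives the asserted rate. Its optimality is the second part of that lemma.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

\subsection{Effective bounds}

Proposition \ref{prop:remainder} and Step 2 of Theorem \ref{thm:analytic} rely on compactness. We therefore obtain no explicit dependence of $C$ and $m_0$ on $\ovr(K)$. By Proposition \ref{prop:optimal} some dependence is necessary, and it would be interesting to know whether $m_0$ can be taken polynomial in $\ovr(K)$.

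\subsection{Related problems}

We have not treated the maps $u\mapsto\Rad(u^i)$ for non-integer $i\in(1,n-1)$, for which we do not know a classification of the points of period two.

Central projection identifies (\ref{eq:Busemann}), for even functions, with the endpoint inequality for the Euclidean Radon transform on $\R^{n-1}$. Its extremizers were determined by Christ \cite{ChristE}, and its stability near a single extremizer was established by Drouot \cite{Drouot}. Galanos \cite{Galanos} recently introduced a continuous-time flow for that inequality in the plane, and proved local subsequential convergence for radial data close to the extremizers. We have not examined whether our method applies to this flow.

\appendix

\section{Regularity along orbits}\label{sec:app}

Throughout, $1\le i\le p$. The first lemma is a quantitative form of the bootstrap in \cite[Appendix A]{MSY}. It uses two facts recalled there, valid for all $s\ge0$: the operator $\Rad:H^s\to H^{s+(n-2)/2}$ is bounded, and
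\[
\norm{fh}_{H^s}\le C\big(\norm f_{H^s}\norm h_\infty+\norm h_{H^s}\norm f_\infty\big)\qquad\forall f,h\in H^s\cap L^\infty
\]
(the Kato--Ponce inequality; see \cite{CRT} for manifolds).

\begin{lem}\label{lem:smoothing}
For every $k$ there is $J=J(n,k)$ such that if $\norm u_\infty\le M$, then
\[
\norm{T_i^Ju-1}_{C^k}\le C(n,k,M)\norm{u-1}_2 .
\]
\end{lem}
\begin{proof}
With $h=u-1$ we have $T_iu-1=\Rad\big(\sum_{l=1}^i\binom il h^l\big)$. The two facts above give
\[
\norm{T_iu-1}_{H^{s+(n-2)/2}}\le C(n,s,M)\norm{u-1}_{H^s}.
\]
Also $\norm{T_iu}_\infty\le M^i$. Iterate, starting from $s=0$, and use the Sobolev embedding.
\end{proof}

The constant in Lemma \ref{lem:smoothing} depends on a supremum bound, which we obtain by comparing a function with its rotations. For the Euclidean Radon transform, regularity of solutions of the Euler--Lagrange equation is known from \cite{CX,ChristE}; here we also need bounds along an orbit.

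\begin{lem}\label{lem:rotation}
For every $w\in L^n$ there exist $\eta,C>0$ such that
\[
\norm{\tau T_i^2u-T_i^2u}_n\le\tfrac12\norm{\tau u-u}_n+C\norm{\tau-\Id}
\]
whenever $\norm{u-w}_n\le\eta$, $\tau\in\mathrm{SO}_n$ and $\norm{\tau-\Id}\le\eta$.
\end{lem}
\begin{proof}
The map $T_i^2$ is continuously differentiable on $L^n$ and commutes with rotations. Its derivative $F$ at $w$ is compact, by Lemma \ref{lem:compact}. If $\eta$ is small, both $u$ and $\tau u$ are close to $w$, and so
\[
\norm{T_i^2(\tau u)-T_i^2u-F(\tau u-u)}_n\le\tfrac14\norm{\tau u-u}_n .
\]
Let $(\varphi_j)$ be an orthonormal basis of spherical harmonics. For some $l$ we have
\[
\norm{Fh}_n\le\tfrac14\norm h_n+l\sum_{j\le l}|\scalar{h,\varphi_j}|\qquad\forall h\in L^n .
\]
Indeed, unit vectors violating this for $l=1,2,\dots$ would tend weakly to $0$ while their images have norm at least $1/4$, contradicting compactness. It remains to note that $|\scalar{\tau u-u,\varphi_j}|=|\scalar{u,\tau^{-1}\varphi_j-\varphi_j}|\le C\norm{\tau-\Id}$.
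\end{proof}

\begin{prop}\label{prop:regularity}
\hfill
\begin{enumerate}
\item If $w\in L^n_+\setminus\{0\}$ and $T_i^2w=w$, then $w$ has a continuous, strictly positive representative.
\item Let $v_m=T_i^mv_0$, where $\norm{v_0}_\infty\le M$ and $\norm{v_m-1}_n\le\kappa_m\to0$. Then $\sup_m\norm{v_m}_\infty$ is bounded by a constant depending only on $n$, $M$ and the sequence $(\kappa_m)$.
\end{enumerate}
\end{prop}
\begin{proof}
For $\eta>0$ set
\[
[f]=\sup\big\{\norm{\tau f-f}_n/\norm{\tau-\Id}:\tau\in\mathrm{SO}_n,\ 0<\norm{\tau-\Id}\le\eta\big\}.
\]
If $f\in L^n$ and $[f]<\infty$, then the weak derivatives of $f$ along the fields $x_a\partial_b-x_b\partial_a$ have $L^n$ norm at most $C[f]$. These fields span every tangent space, so $f\in W^{1,n}(\S^{n-1})$. As $n$ exceeds the dimension of the sphere, Morrey's inequality shows that $f$ has a continuous representative, with
\begin{equation}\label{eq:Morrey}
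\norm f_\infty\le C(\norm f_n+[f]).
\end{equation}

(1) Lemma \ref{lem:rotation} with $u=w$ gives $[w]\le2C$. So $w$ is continuous, and the equation holds pointwise. Positivity follows as in \cite[Appendix A]{MSY}. If $w(\theta)=0$, then $T_iw$ vanishes on $\theta^\perp$, and so $w$ vanishes on $\xi^\perp$ for every unit vector $\xi\perp\theta$. Since $n\ge3$, these hyperplanes cover $\R^n$, and $w=0$.

(2) Take $\eta$ from Lemma \ref{lem:rotation} with $w=1$, and choose $m_1\ge J(n,1)$ such that $\kappa_m\le\eta$ for all $m\ge m_1$. We have $\norm{v_m}_\infty\le M^{i^m}$ for all $m$, so Lemma \ref{lem:smoothing} bounds $[v_{m_1}]$ and $[v_{m_1+1}]$. For $m\ge m_1$, Lemma \ref{lem:rotation} gives $[v_{m+2}]\le\frac12[v_m]+C$. Hence $[v_m]$ is bounded for $m\ge m_1$, and (\ref{eq:Morrey}) completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BC} A.~Bahri and J.-M.~Coron. On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain. \emph{Comm. Pure Appl. Math.} 41 (1988).

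\bibitem{Boyd} D.~W.~Boyd. The power method for $\ell^p$ norms. \emph{Linear Algebra Appl.} 9 (1974).

\bibitem{Brendle} S.~Brendle. Convergence of the Yamabe flow for arbitrary initial energy. \emph{J. Differential Geom.} 69 (2005).

\bibitem{Busemann} H.~Busemann. Volume in terms of concurrent cross-sections. \emph{Pacific J. Math.} 3 (1953).

\bibitem{Christ84} M.~Christ. Estimates for the $k$-plane transform. \emph{Indiana Univ. Math. J.} 33 (1984).

\bibitem{ChristQ} M.~Christ. Quasiextremals for a Radon-like transform. Preprint, 2011.

\bibitem{ChristE} M.~Christ. Extremizers of a Radon transform inequality. arXiv:1106.0719.

\bibitem{CX} M.~Christ and Q.~Xue. Smoothness of extremizers of a convolution inequality. \emph{J. Math. Pures Appl.} 97 (2012).

\bibitem{CRT} T.~Coulhon, E.~Russ and V.~Tardivel-Nachef. Sobolev algebras on Lie groups and Riemannian manifolds. \emph{Amer. J. Math.} 123 (2001).

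\bibitem{Drouot} A.~Drouot. Quantitative form of certain $k$-plane transform inequalities. \emph{J. Funct. Anal.} 268 (2015).

\bibitem{FG} A.~Figalli and F.~Glaudo. On the sharp stability of critical points of the Sobolev inequality. \emph{Arch. Ration. Mech. Anal.} 237 (2020).

\bibitem{FNRZ} A.~Fish, F.~Nazarov, D.~Ryabogin and A.~Zvavitch. The unit ball is an attractor of the intersection body operator. \emph{Adv. Math.} 226 (2011). arXiv:1003.4056.

\bibitem{Galanos} Y.~Galanos. Euler--Lagrange flow monotonicity for the Radon transform. arXiv:2610.39818.

\bibitem{Gardner} R.~J.~Gardner. \emph{Geometric Tomography}, second edition. Cambridge University Press, 2006.

\bibitem{Groemer} H.~Groemer. \emph{Geometric Applications of Fourier Series and Spherical Harmonics}. Cambridge University Press, 1996.

\bibitem{Kaplan} S.~Kaplan. On the growth of solutions of quasi-linear parabolic equations. \emph{Comm. Pure Appl. Math.} 16 (1963).

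\bibitem{Kras} M.~A.~Krasnosel'skii. On a theorem of M.~Riesz. \emph{Soviet Math. Dokl.} 1 (1960).

\bibitem{LX} C.~Lin and G.~Xiong. Fixed and periodic points of the intersection body operators of lower orders. arXiv:2510.26381.

\bibitem{Lin} Y.~Lin. Fixed and periodic points of bi-dual intersection operators. arXiv:2611.23812.

\bibitem{Lutwak} E.~Lutwak. Intersection bodies and dual mixed volumes. \emph{Adv. Math.} 71 (1988).

\bibitem{MSY} E.~Milman, S.~Shabelman and A.~Yehudayoff. Fixed and periodic points of the intersection body operator. arXiv:2408.08171.

\bibitem{PP} G.~Paouris and P.~Pivovarov. Randomized isoperimetric inequalities. In \emph{Convexity and Concentration}, Springer, 2017.

\bibitem{Petty} C.~M.~Petty. Centroid surfaces. \emph{Pacific J. Math.} 11 (1961).

\bibitem{Spektor} S.~Spektor. Quantitative stability of the intersection body operator near the ball, and the dynamical origin of the two-dimensional degeneracy. arXiv:2607.09412.

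\bibitem{Struwe} M.~Struwe. A global compactness result for elliptic boundary value problems involving limiting nonlinearities. \emph{Math. Z.} 187 (1984).

\end{thebibliography}

\end{document}
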